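\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\He}{\mathbb H}
\newcommand{\M}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}

\begin{document}

\title[Regularity of horizontal mean curvature flows]{Regularity of flat and of mean convex horizontal mean curvature flows in Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider weak solutions of the horizontal mean curvature flow in the Heisenberg groups $\He^n$, $n\geq2$. We show that flat solutions of multiplicity one are $C^\infty$, with no a priori bound on their slope. It follows that intrinsic Lipschitz flows, and the flows of strictly mean convex domains given by elliptic regularization, are smooth on an open set of full measure.
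\end{abstract}

\maketitle

\section{Introduction and Statements of the Main Results}

Weak solutions of the horizontal mean curvature flow were constructed by Capogna and Citti \cite{CC} and by Dirr, Dragoni and von Renesse \cite{DDR}. Axisymmetric flows were studied in \cite{FLM}, and mean convex flows are the subject of the recent preprint \cite{BFF}. In Euclidean space, weak flows are known to be smooth near flat points of multiplicity one, by Brakke's theorem \cite{B}, and mean convex flows are smooth outside a small closed set \cite{Wh}. To our knowledge, no result of either kind was available for hypersurfaces of a Heisenberg group. The closest theorems are due to Capogna, Citti and Manfredini. In \cite{CCM2} they prove smoothness for the flow of graphs in a product $G\times\R$, where the equation involves a fixed family of H\"ormander vector fields. In \cite{CCM1} they treat stationary intrinsic graphs in $\He^n$, $n\geq2$, which are limits of Riemannian minimal graphs with a uniform Euclidean Lipschitz bound. Here we prove a local regularity theorem that needs no gradient bound, and deduce almost everywhere regularity for mean convex flows.

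\smallskip

Let $n\geq2$ and let $\omega$ be the standard symplectic form of $\R^{2n-2}$. We realize $\He^n$ as $\R\times\R\times\R^{2n-2}\times\R$ with the product
\[
(x,y,z,s)(x',y',z',s')=\big(x+x',\,y+y',\,z+z',\,s+s'+xy'+\tfrac12\omega(z,z')\big)
\]
and the left invariant orthonormal horizontal frame
\[
X_0=\p_x,\qquad X_1=\p_y+x\p_s,\qquad X_{1+j}=\p_{z_j}+\tfrac12\omega(z,e_j)\p_s\quad(1\leq j\leq 2n-2).
\]
Write $\nabla F=(X_0F,\dots,X_{2n-1}F)$, and let $t$ denote time. A smooth hypersurface $\{F=0\}\subset\He^n\times\R$ with $\nabla F\neq0$ moves by horizontal mean curvature if on it
\begin{equation}\label{flow}
\M F:=F_t-\sum_{i,j}a_{ij}(\nabla F)X_iX_jF=0,\qquad a(\xi)=I-\frac{\xi\otimes\xi}{|\xi|^2}.
\end{equation}
Our notion of weak solution imposes nothing at characteristic points.

\begin{defn}\label{visc}
A relatively closed subset $\Gamma$ of an open set $U\subset\He^n\times\R$ is a \emph{viscosity flow} if $\M F(P)\leq0$ whenever $F$ is smooth near $P\in\Gamma$, $\nabla F(P)\neq0$, and $F|_\Gamma$ has a local minimum at $P$. An open set $E\subset U$ is a \emph{solution} in $U$ if $\Gamma=\p E\cap U$ is a viscosity flow.
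\end{defn}

Since $\M(-F)=-\M F$, the opposite inequality holds at local maxima.

We regard $\He^n\times\R$ as a group, with dilations
\[
\delta_r(x,y,z,s,t)=(rx,ry,rz,r^2s,r^2t).
\]
Its points are written $P=(x,w)$, where $w=(y,z,s,t)$ belongs to the subgroup $W=\{x=0\}$. Sets of the form $\{x=\varphi(w)\}$ are the \emph{intrinsic graphs}. Put
\[
N(w)=\big((y^2+|z|^2)^2+s^2+t^2\big)^{1/4},\quad Q_r=\{N<r\},\quad C_r=(-r,r)\times Q_r,
\]
and $E_{P,r}=\delta_{1/r}(P^{-1}E)\cap C_1$.

\begin{defn}
A set $E\subset C_r$ is \emph{$\eps$-close} to $\psi\in C(Q_r)$ if
\[
C_r\cap\{x<\psi(w)-\eps\}\subset E\subset\{x<\psi(w)+\eps\}.
\]
When $r=1$ and $\psi=0$ we call $E$ \emph{$\eps$-flat}.
\end{defn}

\begin{defn}\label{mult}
A solution $E$ in $U$ has \emph{multiplicity one}, with constant $\lambda\in(0,1)$, if the following holds whenever $P\,C_r\subset U$ and $E_{P,r}$ is $\lambda$-flat: the set of $w\in Q_1$ for which $(-1,1)\times\{w\}$ meets $\p E_{P,r}$ exactly once has measure at least $\lambda|Q_1|$.
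\end{defn}

This rules out, for instance, three nearby parallel hyperplanes. It holds, with any $\lambda$, for the subgraph of any continuous function.

\begin{thm}[Flatness implies $C^\infty$]\label{flat}
Let $E$ be a solution in $C_1$ of multiplicity one, with constant $\lambda$. There is $\bar\eps=\bar\eps(n,\lambda)>0$ such that, if $E$ is $\bar\eps$-flat, then $\Gamma\cap\{w\in Q_{1/2}\}$ is the intrinsic graph of a $C^\infty$ function.
\end{thm}

In particular, a continuous intrinsic graph of small height which solves \eqref{flow} is smooth. This is the counterpart of the small perturbation theorem of Savin \cite{S} and of its parabolic version \cite{Wa}. It is false in $\He^1$, see Remark \ref{H1}.

We argue by improvement of flatness, as in \cite{S}, and we obtain compactness from a Harnack inequality proved with a barrier, as is done for free boundaries in \cite{D,DFS}. For a viscosity proof of Brakke's theorem see \cite{DGS}. The difficulty here is that along a graph the field $X_1$ becomes $\p_y+\varphi\p_s$. At scales below the height of the graph, this is not a perturbation of $\p_y$. Our barrier is a potential of a measurable set, a device of Landis \cite{L} which was used for linear equations on the Heisenberg group in \cite{GuT}. The main point is to compute the potential on each hyperplane $\{x=\text{const}\}$ in the geometry of that hyperplane. The transversal derivative $\p_x$ then acts on the kernel as the operator $-y\p_s$, which is homogeneous of order one.

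A blow-up argument gives the next result, in which the Lipschitz constant is arbitrary.

\begin{thm}[Lipschitz implies $C^\infty$ almost everywhere]\label{lip}
Let the intrinsic graph $\Gamma$ of a function $\varphi$, defined on an open subset of $W$, be a viscosity flow. Assume that for some $\Lambda>0$
\begin{equation}\label{cone}
P^{-1}P'\in\{|x|\leq\Lambda N(w)\}\qquad\text{for all }P,P'\in\Gamma.
\end{equation}
Then $\varphi$ is $C^\infty$ on an open set of full measure.
\end{thm}

Our main application concerns flows through singularities. Let $\Omega\subset\He^n$ be a bounded smooth domain, with a smooth defining function $\rho$ which is positive in $\Omega$. We call $\Omega$ \emph{strictly mean convex} if at each $p\in\p\Omega$
\begin{equation}\label{mc}
\sum_{i,j}(\delta_{ij}-\xi_i\xi_j)X_iX_j\rho(p)<0,
\end{equation}
for $\xi=\nabla\rho/|\nabla\rho|$ when $\nabla\rho(p)\neq0$, and for all $|\xi|\leq1$ when $\nabla\rho(p)=0$. At noncharacteristic points this says that the horizontal mean curvature is positive. Every smooth domain which is uniformly convex in the exponential coordinates $(x,y,z,s-xy/2)$ is an example. The evolution of $\Omega$ is given by the sets $\{u>t\}$, where the arrival time $u$ solves
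\begin{equation}\label{arr}
-\sum_{i,j}a_{ij}(\nabla u)X_iX_ju=1\quad\text{in }\Omega,\qquad u=0\quad\text{on }\p\Omega .
\end{equation}
The equation is understood in the viscosity sense of \cite{ES1,CC}: where a test function has zero horizontal gradient, $a$ is replaced by $I-\xi\otimes\xi$ for some $|\xi|\leq1$.

\begin{thm}[Mean convex flows]\label{convex}
Let $\Omega$ be strictly mean convex, and let $u$ be any limit of the elliptic regularizations \eqref{reg}. Such limits exist and are Lipschitz viscosity solutions of \eqref{arr}. There is an open set $\Omega'\subset\Omega$ with $|\Omega\setminus\Omega'|=0$ on which $u$ is $C^\infty$ and $\nabla u\neq0$.

In particular, for almost every $t>0$ the front $\{u=t\}$ is a smooth noncharacteristic hypersurface outside a closed set of zero Euclidean $\mathcal H^{2n}$ measure.
\end{thm}

We do not address uniqueness for \eqref{arr} or the dimension of the singular set. Also, Definition \ref{mult} is a condition at all scales. We verify it for graphs and for mean convex flows, but we do not know whether it follows in general from an area bound at one scale, as in the Euclidean theory.

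\smallskip

Section 2 contains the construction of the barrier. The Harnack inequality and the improvement of flatness are proved in Sections 3 and 4. From them we derive Theorems \ref{flat} and \ref{lip} in Section 5, and Theorem \ref{convex} in Section 6.

\section{A barrier}

In Sections 2--5 we allow an arbitrary left invariant metric. That is, we fix a positive definite symmetric matrix $A$ and take in \eqref{flow}
\[
a(\xi)=A-\frac{A\xi\otimes A\xi}{\xi\cdot A\xi}.
\]
Constants that depend only on $n,\lambda,A$ are called universal.

Let $S_x(y,z,s,t)=(y,z,s-xy,t)$. For $P_0=(x_0,w_0)$ and $P=(x,w)$,
\begin{equation}\label{transl}
P_0^{-1}P=\big(x-x_0,\ S_{x_0}(w_0^{-1}w)\big).
\end{equation}
Thus left translations and dilations map intrinsic graphs to intrinsic graphs. They also preserve Definitions \ref{visc} and \ref{mult}.

Let $e_0=\nabla x$. The row and the column of index $0$ of $a(e_0)$ vanish, and the remaining block is positive definite. On $W$ consider the fields
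\[
Z_0=-y\p_s,\qquad Z_1=\p_y,\qquad Z_i=X_i\quad(i\geq2).
\]
Each of them lowers the degree of a $\delta_r$-homogeneous function by one. Set
\[
\cL=\sum_{i,j\geq1}a_{ij}(e_0)X_iX_j,\qquad L=\sum_{i,j\geq1}a_{ij}(e_0)Z_iZ_j,\qquad |X^2g|=\sum_{i,j\geq0}|X_iX_jg|.
\]
Because $n\geq2$, the operator $L$ is a sub-Laplacian on $\R\times\He^{n-1}$, and $\p_t-L$ is hypoelliptic on $W$ \cite{H}.

We view a smooth function $\psi(w)$ as a function of $(x,w)$, and define
\[
\cR\psi(w)=-\M(x-\psi)\quad\text{evaluated at }(\psi(w),w).
\]
Its graph solves \eqref{flow} exactly when $\cR\psi=0$. All $C^j$ norms are Euclidean. We first linearize $\M$.

\begin{lem}\label{lin}
Given $R,M\geq1$ there are $\eta_0,C>0$ with the following property. Let $\|\psi\|_{C^2(Q_R)}\leq\eta$ and $0<\eps\leq\eta\leq\eta_0$. Let $P=(x,w)$ satisfy $w\in Q_R$ and $|x-\psi(w)|\leq\eps$, and let $g$ be smooth near $P$ with $|\nabla g(P)|\leq M$. Then at $P$ the function $F=x-\psi-\eps g$ satisfies $\nabla F\neq0$ and
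\begin{equation}\label{expand}
\big|\M F+\cR\psi-\eps(\cL g-g_t)\big|\leq C\eta\eps\,(1+|X^2g|).
\end{equation}
\end{lem}

\begin{proof}
We have $\nabla F=e_0-\nabla\psi-\eps\nabla g=e_0+O(\eta)$ and, as $X_iX_jx=0$,
\[
\M F=\Big(-\psi_t+\sum a_{ij}(\nabla F)X_iX_j\psi\Big)+\eps\Big(-g_t+\sum a_{ij}(\nabla F)X_iX_jg\Big).
\]
The second bracket equals $\cL g-g_t+O(\eta|X^2g|)$. The quantities $\nabla\psi$ and $X_iX_j\psi$ are $O(\eta)$, and they change by $O(\eta\eps)$ when $x$ is replaced by $\psi(w)$. Hence the first bracket equals $-\cR\psi+O(\eta\eps)$.
\end{proof}

With a constant $g$ we obtain
\begin{equation}\label{shift}
|\cR(\psi+\alpha\eps)-\cR\psi|\leq C\eta\eps\qquad\text{for }|\alpha|\leq1.
\end{equation}

Let $Q^-=(0,0,0,-3)\,Q_1$, a copy of $Q_1$ lying in its past.

\begin{lem}\label{barrier}
There are universal $R,C\geq1$ and $c\in(0,1)$, with $Q_1\cup Q^-\subset Q_{R/2}$, such that the following holds. For each compact $K\subset Q^-$ with $|K|\geq\lambda|Q_1|/4$ there is a continuous function $b$ on $(-1,1)\times W$, smooth where $w\notin K$, such that
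\begin{enumerate}
\item $b\leq1$ everywhere, $b\geq c$ if $w\in Q_1$, and $b\leq0$ if $w\notin Q_{R/2}$;
\item $|\nabla b|\leq C$ and $\cL b-b_t\geq c\,(1+|X^2b|)$ if $w\in Q_R\setminus K$.
\end{enumerate}
\end{lem}

\begin{proof}
The homogeneous dimension of $W$ is $q=2n+3$. So $N^{-\beta}$ is integrable near $0$ if $\beta<q$, and near infinity if $\beta>q$. Let $\Phi$ be the heat kernel of $L$, extended by $0$ for $t\leq0$. It is a fundamental solution of $\p_t-L$, smooth in $W\setminus\{0\}$ and homogeneous of degree $2-q$ \cite[Section 3]{F}. It is positive for $t>0$ by the strong maximum principle \cite{Bo}. For $w\neq0$ define
\[
\Phi_1(w)=\int_W\big(\Phi(w)-\Phi(v^{-1}w)\big)N(v)^{-q-1/2}\,dv .
\]
The bracket is $O(N(v))$ as $v\to0$, integrable near $v=w$, and bounded at infinity. Hence the integral converges absolutely, locally uniformly in $w\neq0$. The function $\Phi_1$ is homogeneous of degree $3/2-q$, and by Fubini's theorem
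\begin{equation}\label{kernel}
(L-\p_t)\Phi_1=N^{-q-1/2}\qquad\text{in }W\setminus\{0\}
\end{equation}
in the sense of distributions. By hypoellipticity $\Phi_1$ is smooth there.

For $f$ smooth in $W\setminus\{0\}$ and $v\in W$, put
\[
f^v(x,w)=f\big(S_x(v^{-1}w)\big),\qquad w\neq v.
\]
Then
\begin{equation}\label{key}
X_i(f^v)=(Z_if)^v\quad\text{for all }i\geq0,\qquad \p_t(f^v)=(f_t)^v.
\end{equation}
For $v=0$ this follows by differentiating $f(y,z,s-xy,t)$. The general case follows by left invariance.

Let $\gamma\in(0,1)$ and
\[
f=\Phi+\gamma\Phi_1,\qquad B(x,w)=\int_Kf^v(x,w)\,dv .
\]
The map $v\mapsto S_x(v^{-1}w)$ preserves Lebesgue measure. The kernels $\Phi,\Phi_1$ are locally integrable and vanish at infinity. Therefore the integrals of $|\Phi^v|$ and $|\Phi_1^v|$ over $Q^-$ are bounded and tend to $0$ as $w\to\infty$, uniformly for $|x|<1$. For the same reasons $B$ is continuous and $B\leq C_1$, with $C_1$ universal.

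If $w\in Q_1$ and $v\in Q^-$, then $S_x(v^{-1}w)$ lies in a fixed compact subset of $\{t\geq1\}$. So $\int_K\Phi^v\,dv\geq3c_1$ for $w\in Q_1$, with $c_1>0$ universal. Fix $\gamma$ so small that $B\geq2c_1$ for $w\in Q_1$. Then fix $R$ so large that $Q_1\cup Q^-\subset Q_{R/2}$ and $B\leq c_1$ for $w\notin Q_{R/2}$. The function $b=(B-c_1)/C_1$ satisfies (1).

For $w\notin K$ we may differentiate under the integral sign. If $w\in Q_R$, the argument of $f$ stays in a fixed bounded set, on which
\[
|Z_if|\leq CN^{1/2-q},\qquad|Z_iZ_jf|\leq CN^{-1/2-q}\qquad(i,j\geq0).
\]
Set $J=\int_KN\big(S_x(v^{-1}w)\big)^{-q-1/2}dv$. From \eqref{kernel} and \eqref{key},
\[
|\nabla b|\leq C,\qquad|X^2b|\leq CJ,\qquad \cL b-b_t=\gamma J/C_1 .
\]
Since $J\geq c|K|$, this gives (2).
\end{proof}

\section{Harnack inequality}

From now on $R$ and $c$ are the constants of Lemma \ref{barrier}.

\begin{thm}[Harnack inequality]\label{harnack}
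The following holds for a universal $\eta>0$. Let $E$ be a solution of multiplicity one in $C_R$ which is $\eps$-close to a smooth function $\psi$, where
\[
0<\eps\leq\eta,\qquad\|\psi\|_{C^2(Q_R)}\leq\eta,\qquad|\cR\psi|\leq\eta\eps\quad\text{in }Q_R .
\]
Then one of the inequalities
\[
x-\psi(w)\geq-(1-c)\eps,\qquad x-\psi(w)\leq(1-c)\eps
\]
holds on the whole of $\Gamma\cap\{w\in Q_1\}$.
\end{thm}

\begin{proof}
On $\Gamma$ we have $|x-\psi|\leq\eps$ and $|x|\leq2\eta$. If $2\eta<\lambda$, Definition \ref{mult} applies in the cylinder $(-1,1)\times Q^-$. Thus $\Gamma$ has exactly one point over each element of a Borel subset of $Q^-$ of measure at least $\lambda|Q_1|$. Split this subset according to the sign of $x-\psi$ at that point. We find a compact $K\subset Q^-$, with $|K|\geq\lambda|Q_1|/4$, such that either $x\geq\psi$ on all of $\Gamma\cap\{w\in K\}$, or $x\leq\psi$ on all of it. Let $b$ be the barrier associated with $K$.

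In the first case consider
\[
F=x-\psi+\eps(1-b).
\]
By Lemma \ref{barrier}(1), $F\geq0$ at the points of $\Gamma$ with $w\in K$ or $w\notin Q_{R/2}$. Suppose that $F$ is negative somewhere on $\Gamma$. Then $F|_\Gamma$ attains its minimum at a point $P$ with $w\in Q_{R/2}\setminus K$, and $F$ is smooth near $P$. Lemma \ref{lin} with $g=b-1$ and Lemma \ref{barrier}(2) give $\nabla F(P)\neq0$ and
\[
\M F(P)\geq-\eta\eps+\eps(c-C\eta)(1+|X^2b|)>0
\]
for $\eta$ small. This contradicts Definition \ref{visc}. Hence $F\geq0$ on $\Gamma$, and the first inequality follows because $b\geq c$ over $Q_1$.

In the second case the same computation, with $g=1-b$, shows that $x-\psi-\eps(1-b)$ cannot have a positive maximum on $\Gamma$. This gives the second inequality.
\end{proof}

\begin{rem}\label{sides}
Suppose that $E$ is $\frac12$-flat, and that $|x-\psi'|\leq\eps'$ on the part of $\Gamma$ lying over an open subset of $Q_1$. Then $\{x<\psi'-\eps'\}\subset E\subset\{x<\psi'+\eps'\}$ in the part of $C_1$ over that subset. Indeed $E$ is open, and $\chi_E$ is constant on every segment that misses $\Gamma$. So, to verify closeness, it suffices to locate $\Gamma$.
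\end{rem}

\section{Improvement of flatness}

To reach $C^\infty$ regularity we approximate $\Gamma$ by polynomials of arbitrary degree, as in \cite{LZ}. Give $y,z$ weight one and $s,t$ weight two, and fix an integer $\ell\geq2$. Constants may now depend on $\ell$.

Let $\cP$ be the space of polynomials on $W$ of weighted degree at most $\ell$ which vanish at $0$. For $\psi\in\cP$, let $\|\psi\|$ be the sum of the absolute values of the coefficients. Let $Tf$ be the part of weighted degree at most $\ell-2$ of the Taylor series of $f$ at $0$. We call $\psi\in\cP$ \emph{admissible} if $T\cR\psi=0$. The rescaling $\psi_r=r^{-1}\psi\circ\delta_r$ satisfies
\begin{equation}\label{scal}
\cR\psi_r=r\,(\cR\psi)\circ\delta_r,\qquad\text{and}\qquad\|\psi_r\|\leq\|\psi\|\quad\text{if }r\leq1 .
\end{equation}
In particular it preserves admissibility.

The function $(\psi,w)\mapsto\cR\psi(w)$ is smooth on $\cP\times W$ and vanishes for $\psi=0$. Its differential in $\psi$ at $0$ is $\p_t-L$. So $\cR\psi-(\p_t-L)\psi$ is $O(\|\psi\|^2)$ in $C^\ell(\overline Q_1)$. As $(\p_t-L)\psi$ has weighted degree at most $\ell-2$, Taylor's formula gives
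\begin{equation}\label{resid}
|\cR\psi|\leq C\|\psi\|^2N^{\ell-1}\quad\text{in }Q_1,\qquad\text{if $\psi$ is admissible and }\|\psi\|\leq1 .
\end{equation}
Moreover, $\psi\mapsto T\cR\psi$ is a submersion at $0$. Indeed, if $f$ is a polynomial of weighted degree at most $\ell-2$ and $I=\int_0^t$, then the finite sum $\psi=\sum_{j\geq0}(IL)^jIf$ belongs to $\cP$ and solves $(\p_t-L)\psi=f$.

\begin{lem}[Improvement of flatness]\label{improve}
There are $\theta\in(0,1/2)$ and $\eta_1,C_0>0$ with the following property. Let $E$ be a solution of multiplicity one in $C_1$, with $0\in\Gamma$. Assume that $E$ is $\eps$-close to an admissible $\psi$, where
\[
0<\eps\leq\eta_1,\qquad\|\psi\|\leq\eta_1,\qquad|\cR\psi|\leq\eta_1\eps\quad\text{in }Q_1 .
\]
Then there is an admissible $\psi'$ such that $\|\psi'-\psi\|\leq C_0\eps$ and
\[
|x-\psi'(w)|\leq\theta^{\ell+1/2}\eps\qquad\text{on }\Gamma\cap\{w\in Q_\theta\}.
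\]
\end{lem}

\begin{proof}
The constants $\theta$ and $C_0$ are chosen in Step 3, and depend only on estimates for $\p_t-L$. If no $\eta_1$ works, there are $E_k,\psi_k,\eps_k$ which satisfy the hypotheses with $\eta_1=1/k$ and for which the conclusion fails.

\medskip

\textbf{Step 1 -- Compactness.} Along a subsequence, the sets
\[
\Sigma_k=\Big\{\Big(\frac{x-\psi_k(w)}{\eps_k},\,w\Big):(x,w)\in\Gamma_k\Big\}\subset[-1,1]\times Q_1
\]
converge in the sense of Kuratowski to a relatively closed set $\Sigma$. This set has at least one point over each $w\in Q_1$. We claim that it has only one.

Fix $w_0\in Q_1$, and let $o(r)$ be the oscillation of the first coordinate on the part of $\Sigma$ over $w_0\overline Q_r$. Fix $r$ so small that $Rr<1$ and $w_0\overline Q_{Rr}\subset Q_1$, and let $\beta>o(Rr)/2$. There is $\alpha\in[-1,1]$ such that, for large $k$,
\[
|x-\psi_k-\alpha\eps_k|\leq\beta\eps_k\qquad\text{on }\Gamma_k\cap\{w\in w_0\overline Q_{Rr}\}.
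\]
We apply Theorem \ref{harnack} to $\delta_{1/r}\big((0,w_0)^{-1}E_k\big)\cap C_R$, with
\[
\psi(w)=r^{-1}\big(\psi_k(w_0\,\delta_rw)+\alpha\eps_k\big),\qquad\eps=\beta\eps_k/r .
\]
Since $r$ and $\beta$ are fixed, $\psi\to0$ in $C^2(Q_R)$, and $\cR\psi=o(\eps)$ by \eqref{shift} and the invariance of the equation. In view of Remark \ref{sides}, the hypotheses hold for large $k$. Letting $k\to\infty$, and then $\beta\downarrow o(Rr)/2$, we find
\[
o(r/2)\leq(1-c/2)\,o(Rr).
\]
Hence the oscillation tends to $0$ with $r$, which proves the claim.

Being closed, $\Sigma$ is the graph of a continuous function $h$ with $|h|\leq1$. Moreover
\begin{equation}\label{conv}
\frac{x-\psi_k(w)}{\eps_k}-h(w)\to0\quad\text{on }\Gamma_k,\text{ locally uniformly in }w\in Q_1 .
\end{equation}
Since $0\in\Gamma_k$ and $\psi_k(0)=0$, we have $h(0)=0$.

\medskip

\textbf{Step 2 -- The limit equation.} Let $g(w)$ be smooth, and let $h-g$ have a strict local minimum at $w_0$. By \eqref{conv}, the restriction of $x-\psi_k-\eps_kg$ to $\Gamma_k$ has a local minimum at points $P_k\to(0,w_0)$. Definition \ref{visc} and \eqref{expand} give
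\[
\limsup_{k\to\infty}\,(\cL g-g_t)(P_k)\leq0 .
\]
On $\{x=0\}$ we have $\cL g=Lg$, so $g_t\geq Lg$ at $w_0$. Maxima are treated in the same way. Thus $h$ is a viscosity solution of
\[
h_t=Lh\qquad\text{in }Q_1 .
\]
Continuous viscosity solutions of a linear degenerate elliptic equation with smooth coefficients are distributional solutions \cite{I}. By hypoellipticity $h$ is smooth, and each of its derivatives is bounded on $\overline Q_{1/2}$ by a constant independent of $h$.

\medskip

\textbf{Step 3 -- The new polynomial.} Let $\pi\in\cP$ be the part of weighted degree at most $\ell$ of the Taylor series of $h$ at $0$. Since $\p_t-L$ is homogeneous, $\pi_t=L\pi$. By Step 2,
\[
\|\pi\|\leq C_*,\qquad|h-\pi|\leq C_*N^{\ell+1}\quad\text{in }Q_{1/2},
\]
with $C_*$ independent of $h$. We take $C_0=C_*+1$, and $\theta$ with $C_*\theta^{1/2}\leq1/2$.

The $\psi_k$ are admissible and tend to $0$, so $\eps_k^{-1}T\cR(\psi_k+\eps_k\pi)\to\pi_t-L\pi=0$. As $T\cR$ is a submersion at $0$, there are admissible $\psi_k'$ with
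\[
\eps_k^{-1}\|\psi_k'-\psi_k-\eps_k\pi\|\to0 .
\]
By \eqref{conv}, $\psi_k'$ satisfies the conclusion of the lemma for large $k$. This is a contradiction.
\end{proof}

\section{The proofs of Theorems \ref{flat} and \ref{lip}}

We begin by iterating Lemma \ref{improve}.

\begin{prop}\label{finite}
For each integer $j\geq1$ there is $\bar\eps_j=\bar\eps_j(n,\lambda,A)>0$ such that, if $E$ is an $\bar\eps_j$-flat solution of multiplicity one in $C_1$, then $\Gamma\cap\{w\in Q_{1/2}\}$ is the intrinsic graph of a $C^j$ function.
\end{prop}

\begin{proof}
Take $\ell=2j$. Suppose first that $0\in\Gamma$ and that $E$ is $\eps_0$-flat, with $\eps_0$ small. Put $r_k=\theta^k$ and $\eps_k=\eps_0r_k^{\ell-1/2}$. We construct admissible polynomials $\Psi_k$, with $\Psi_0=0$, such that
\begin{gather}
|x-\Psi_k(w)|\leq r_k\eps_k\qquad\text{on }\Gamma\cap\{w\in Q_{r_k}\},\label{it1}\\
\|(\Psi_{k+1}-\Psi_k)_{r_k}\|\leq C_0\eps_k.\label{it2}
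\end{gather}
Assume that $\Psi_0,\dots,\Psi_k$ have been found. By \eqref{it2}, a coefficient of weighted degree $i\leq\ell$ changes at step $m$ by at most $C_0\eps_0r_m^{\ell+1/2-i}$. Hence $\|\Psi_k\|\leq C\eps_0$, with $C$ independent of $k$. In particular the points in \eqref{it1} lie in $C_{r_k}$. By Remark \ref{sides}, $E_{0,r_k}$ is $\eps_k$-close to $\psi=(\Psi_k)_{r_k}$. By \eqref{scal} and \eqref{resid},
\[
\|\psi\|\leq C\eps_0\leq\eta_1,\qquad|\cR\psi|\leq C\eps_0^2r_k^\ell\leq\eta_1\eps_k\quad\text{in }Q_1,
\]
provided $\eps_0$ is small, independently of $k$. Lemma \ref{improve} gives $\psi'$, and $\Psi_{k+1}=\psi'_{1/r_k}$ completes the induction.

The $\Psi_k$ converge to some $\Psi\in\cP$, with $\|\Psi\|\leq C\eps_0$ and $|\Psi-\Psi_k|\leq C\eps_0r_k^{\ell+1/2}$ in $Q_{r_k}$. Therefore
\begin{equation}\label{point}
|x-\Psi(w)|\leq C\eps_0N(w)^{\ell+1/2}\qquad\text{on }\Gamma .
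\end{equation}

Now let $E$ be $\bar\eps_j$-flat, and let $P_0=(x_0,w_0)\in\Gamma$ with $w_0\in Q_{3/4}$. For a dimensional $r_*>0$ we have $P_0C_{r_*}\subset C_1$, and $E_{P_0,r_*}$ is $(2\bar\eps_j/r_*)$-flat. If $\bar\eps_j$ is small, \eqref{point} applies to this set. We use \eqref{transl} and the inequality $N(v)\leq C|v|^{1/2}$, valid on bounded sets. They yield a polynomial $p_{P_0}$, of bounded degree and with bounded coefficients, such that
\[
|x-p_{P_0}(w)|\leq C|w-w_0|^{j+1/4}
\]
for all $(x,w)\in\Gamma$ with $w$ in a Euclidean ball of fixed radius around $w_0$. Taking $w=w_0$ shows that $\Gamma$ is a graph over $Q_{3/4}$. Its defining function is locally $C^{j,1/4}$ by Campanato's characterization of H\"older spaces \cite{Ca}.
\end{proof}

The threshold $\bar\eps_j$ depends on $j$. The next lemma removes this dependence, and also allows tangent planes of any slope. If $\Gamma$ is the graph of $\varphi$ and $P_0=(x_0,w_0)\in\Gamma$, then $\delta_{1/r}(P_0^{-1}\Gamma)$ is the graph of
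\[
\varphi_{w_0,r}(v)=r^{-1}\big(\varphi(w_0\,S_{-x_0}\delta_rv)-x_0\big).
\]

\begin{lem}\label{tangent}
Let the graph of a continuous function $\varphi$ be a viscosity flow. Suppose that for some $r_k\to0$ the functions $\varphi_{w_0,r_k}$ converge, uniformly near $0$, to a linear function $l(y,z)$. Then $\varphi$ is $C^\infty$ near $w_0$.
\end{lem}

\begin{proof}
Write $l=\alpha y+\omega(z,\zeta)$ with $\alpha\in\R$ and $\zeta\in\R^{2n-2}$. The linear map
\[
M(x,y,z)=(x-l(y,z),\,y,\,z+y\zeta)
\]
preserves the form $xy'-x'y+\omega(z,z')$. It therefore induces an automorphism $\Pi$ of $\He^n\times\R$ which fixes $t$ and commutes with dilations. Since $\Pi$ fixes the points $(x,0)$, it has the form $\Pi(x,w)=(x-l(y,z),\chi(w))$, with $\chi$ a diffeomorphism of $W$. It maps viscosity flows for the matrix $A$ to viscosity flows for $MAM^T$.

The images under $\Pi$ of the graphs of $\varphi_{w_0,r_k}$ are thus continuous graphs. They solve one fixed equation, and converge to $\{x=0\}$ near the origin. After a fixed dilation, Proposition \ref{finite} applies to them for any given $j$ and all large $k$. So for each $j$ the function $\varphi$ is $C^j$ in some neighborhood $U_j$ of $w_0$.

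At every $w_1\in U_1$ the function $\varphi$ is differentiable, so $\varphi_{w_1,r}$ converges locally uniformly to a linear function of $(y,z)$. By what we have just proved, $\varphi$ is $C^j$ near $w_1$ for every $j$. Hence $\varphi\in C^\infty(U_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
Take $\bar\eps=\bar\eps_1$. By Proposition \ref{finite}, $\Gamma$ is a $C^1$ graph over $Q_{1/2}$. Lemma \ref{tangent} then applies at each of its points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lip}]
By \eqref{cone} and \eqref{transl}, $\varphi$ is continuous and its time slices are intrinsic Lipschitz functions in the sense of \cite{FSS}. The Rademacher theorem of that paper states that such functions are intrinsically differentiable almost everywhere, that is, their rescalings converge locally uniformly to a linear function of $(y,z)$. By Fubini's theorem, for almost every $w$,
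\[
\beta(w,r):=\inf_{l\text{ linear}}\ \sup_{Q_1\cap\{t=0\}}|\varphi_{w,r}-l(y,z)|\to0\qquad\text{as }r\to0 .
\]
By Egorov's theorem, almost all of the domain is covered by countably many compact sets $K$ on which this convergence is uniform. A subset of a line has at most countably many points that are isolated from the left. So almost every $w_0\in K$ is the limit of points
\[
w_k=w_0\,(0,0,0,-2r_k^2)\in K,\qquad r_k\downarrow0 .
\]
It suffices to show that $\varphi$ is smooth near such a point.

Condition \eqref{cone} is invariant under translations and dilations. It makes the functions $\varphi_{w_0,r_k}$ locally bounded and equicontinuous. A subsequence converges locally uniformly on $W$ to a function $\varphi_\infty$ with $|\varphi_\infty|\leq\Lambda N$. Its graph $\Gamma_\infty$ is a viscosity flow, since strict minima persist under uniform convergence. We have $\beta(w_k,mr_k)\to0$ for every $m>0$. Therefore the slice of $\Gamma_\infty$ at time $-2$ is a hyperplane $\{x=x_*+l(y,z)\}$.

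We claim that $\Gamma_\infty$ coincides with this hyperplane at all later times. Let $\Theta=(1+N^4)^{1/2}$. On $\{|x|\leq\Lambda N\}$ the derivatives $\Theta_t$ and $X_iX_j\Theta$ are bounded. For $C'$ large and any $\sigma>0$, the functions
\[
F_\pm=\sigma\big(\Theta+C'(t+2)\big)\pm(x-x_*-l)
\]
therefore satisfy $X_0F_\pm=\pm1$ and $\M F_\pm>0$ on $\Gamma_\infty$. So they have no local minimum on $\Gamma_\infty$. On $\Gamma_\infty\cap\{t\geq-2\}$ they tend to $+\infty$ at infinity, and they are positive at $t=-2$. Hence $F_\pm\geq0$ on that set, and the claim follows as $\sigma\to0$.

Since $\varphi_\infty(0)=0$, we get $\varphi_\infty=l$ near $0$, and Lemma \ref{tangent} applies.
\end{proof}

\begin{rem}\label{H1}
Theorem \ref{flat} fails in $\He^1$, where nonsmooth minimal surfaces are well known, see for instance \cite{Ri}. If $f$ is smooth and $|f'|\leq1/2$, then $F=x-f(s-xy)$ satisfies $X_1F=0$ and $X_0F>0$ in $C_1$, so $\M F=0$. By uniform approximation, $\{x=\eps|s-xy|\}$ is a viscosity flow for small $\eps$. It is a continuous intrinsic graph of height at most $2\eps$, and it is not $C^1$.
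\end{rem}

\section{Application to mean convex flows}

In this section $A=I$, and $\Omega$ is strictly mean convex. We use the elliptic regularization of Evans and Spruck \cite{ES1}, combined with a Riemannian approximation as in \cite{CC}. For $\kappa\in(0,1)$ put $X_{2n}=\kappa\p_s$ and $\nabla_\kappa u=(\nabla u,X_{2n}u)$. Consider
\begin{equation}\label{reg}
\sum_{i,j=0}^{2n}(\delta_{ij}-\xi^\kappa_i\xi^\kappa_j)X_iX_ju_\kappa=-1\quad\text{in }\Omega,\qquad u_\kappa=0\quad\text{on }\p\Omega,
\end{equation}
where
\[
V_\kappa=(|\nabla_\kappa u_\kappa|^2+\kappa^2)^{1/2},\qquad\xi^\kappa=\nabla_\kappa u_\kappa/V_\kappa .
\]

\begin{lem}\label{exist}
For small $\kappa$, problem \eqref{reg} has a solution $u_\kappa\in C^\infty(\overline\Omega)$, with Euclidean Lipschitz constant bounded independently of $\kappa$. Every uniform limit $u$ along a sequence $\kappa\to0$ is a viscosity solution of \eqref{arr}, and $E=\{t<u(p)\}$ is a solution in $\Omega\times\R$ in the sense of Definition \ref{visc}.
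\end{lem}

\begin{proof}
We estimate a solution $v$ of \eqref{reg} with right hand side $-\sigma$, $\sigma\in[0,1]$. On the function $M-\frac12(x^2+y^2+|z|^2)$ the operator is at most $1-2n<-1$. So $0\leq v\leq M$, with $M=M(\Omega)$, by the maximum principle.

Next, there are $\rho_0,\kappa_0,c_0>0$ such that, for $\kappa\leq\kappa_0$ and $m\geq1$, the operator applied to $m\rho$ is at most $-c_0m$ in $\overline\Omega\cap\{\rho\leq\rho_0\}$. Indeed, the terms with an index equal to $2n$ are $O(\kappa m)$. Along any sequence of points tending to $p\in\p\Omega$, with $\kappa\to0$, the horizontal part of the vector $\xi^\kappa$ of $m\rho$ subconverges to one of the vectors allowed in \eqref{mc}. The assertion follows by compactness. Taking $m$ large we obtain $0\leq v\leq m\rho$ near $\p\Omega$. This bounds the Euclidean gradient of $v$ on $\p\Omega$.

A right invariant field $Y$ commutes with all the $X_i$. So $Yv$ solves a linear elliptic equation without zero order term, and $|Yv|$ attains its maximum on $\p\Omega$. Right invariant fields span the tangent space, so the gradient is bounded in $\Omega$, uniformly in $\kappa$ and $\sigma$. Existence now follows from the method of continuity in $\sigma$, the global H\"older estimate for the gradient \cite[Theorem 13.7]{GT}, and Schauder theory.

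Passing to the limit at the contact points of $u_\kappa$ with a test function shows that $u$ solves \eqref{arr}. Finally, let $F|_\Gamma$ have a local minimum at $P\in\Gamma=\{t=u\}$, with $F(P)=0$ and $\nabla F(P)\neq0$. Since $u$ is Lipschitz, $F_t(P)\neq0$. Hence $F=\mu\cdot(t-g(p))$ near $P$, with $\mu,g$ smooth, $\mu\neq0$ and $\nabla g\neq0$. Because $a(\xi)\xi=0$,
\[
\M F(P)=\mu\Big(1+\sum a_{ij}(\nabla g)X_iX_jg\Big).
\]
The function $g$ touches $u$ from below if $\mu>0$, and from above if $\mu<0$. In both cases \eqref{arr} gives $\M F(P)\leq0$.
\end{proof}

Fix such a limit $u$. The next lemma adapts the compensated compactness argument of \cite{ES4}; see also \cite{MS}.

\begin{lem}\label{calib}
We have $\nabla u\neq0$ almost everywhere. Moreover, there is a measurable $\xi:\Omega\to\R^{2n}$ such that
\begin{equation}\label{cal}
|\xi|\leq1,\qquad\xi\cdot\nabla u=|\nabla u|\quad\text{a.e.},\qquad\sum_iX_i\xi_i\leq0\quad\text{in }\mathcal D'(\Omega).
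\end{equation}
\end{lem}

\begin{proof}
Equation \eqref{reg} reads $\sum_{i=0}^{2n}X_i\xi_i^\kappa=-1/V_\kappa$. The divergence theorem gives $\int_\Omega V_\kappa^{-1}\leq C$. Along a subsequence, the measures $V_\kappa^{-1}dp$ converge weakly to a measure $\nu\geq0$. We may also assume that $V_\kappa$ and the horizontal part of $\xi^\kappa$ converge weakly$^*$ in $L^\infty$, to $V$ and $\xi$. Then $|\xi|\leq1$, $\sum X_i\xi_i=-\nu$ and $|\nabla u|\leq V$.

For $\phi\in C_c^\infty(\Omega)$, the uniform convergence of $u_\kappa$ gives
\begin{align*}
\int\phi\,\xi^\kappa\cdot\nabla_\kappa u_\kappa&=\int\frac{\phi u_\kappa}{V_\kappa}-\int u_\kappa\,\xi^\kappa\cdot\nabla_\kappa\phi\\
&\to\int\phi u\,d\nu-\int u\,\xi\cdot\nabla\phi=\int\phi\,\xi\cdot\nabla u .
\end{align*}
On the other hand $\xi^\kappa\cdot\nabla_\kappa u_\kappa=V_\kappa-\kappa^2/V_\kappa=V_\kappa+O(\kappa)$. Thus $V=\xi\cdot\nabla u\leq|\nabla u|\leq V$, which proves \eqref{cal}. For the set $D=\{\nabla u=0\}$ we conclude that
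\[
|D|^2\leq\int_DV_\kappa\int_DV_\kappa^{-1}\leq C\int_DV_\kappa\to C\int_D|\nabla u|=0.\qedhere
\]
\end{proof}

Property \eqref{cal} is a form of the one-sided minimality used by White \cite{Wh}. It gives multiplicity one at every scale.

\begin{lem}\label{one}
If a Lipschitz function $u$ satisfies \eqref{cal}, then $E=\{t<u\}$ satisfies the condition of Definition \ref{mult} with a constant $\lambda=\lambda(n)$.
\end{lem}

\begin{proof}
The existence of a field as in \eqref{cal} is invariant under translations and dilations. So we may assume that $E\cap C_1$ is $\lambda$-flat, with $\lambda<1/4$. Let $0\leq g\in C_c^\infty(C_1)$, and put $G(p)=\int_{u(p)}^\infty g(p,t)\,dt$. This is a nonnegative Lipschitz function with compact support, so $\int\xi\cdot\nabla G\geq0$. By \eqref{cal} it follows that
\begin{equation}\label{out}
\int g(p,u(p))\,|\nabla u|\,dp\leq\iint_{\{t>u\}}|\nabla g|\,dp\,dt .
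\end{equation}
Fix $\zeta\in C_c^\infty(Q_1)$ with $0\leq\zeta\leq1$ and $\int\zeta\geq\frac34|Q_1|$. Take $g=\zeta(w)f(x)$, where $f$ is supported in $[-2\lambda,2\lambda]$, equals $1$ on $[-\lambda,\lambda]$, and is monotone on each side of that interval. In $C_1$ we have $\{t>u\}\subset\{x\geq-\lambda\}$. So the right hand side of \eqref{out} is at most $\int\zeta+C\lambda$, with $C=C(n)$.

Let $\mathfrak n(w)\geq1$ be the number of points of $\Gamma$ on $(-1,1)\times\{w\}$. We have $|\nabla u|\geq|\p_xu|$, and $f=1$ on $\Gamma\cap C_1$. By the area formula in the variable $x$, the left hand side of \eqref{out} is at least $\int\zeta\mathfrak n$. Hence $\int\zeta(\mathfrak n-1)\leq C\lambda$, and
\[
|\{\mathfrak n=1\}|\geq\int\zeta-C\lambda\geq\tfrac12|Q_1|\geq\lambda|Q_1|
\]
if $\lambda$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{convex}]
The existence statement is Lemma \ref{exist}. By Rademacher's theorem and Lemma \ref{calib}, at almost every $p_0\in\Omega$ the function $u$ is differentiable and $\nabla u(p_0)\neq0$. Fix such a point, and let $P_0=(p_0,u(p_0))$.

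The unitary group acts on $\He^n$ by isometric automorphisms, transitively on horizontal directions. This action preserves Definition \ref{visc} and the existence of a field as in \eqref{cal}. So we may assume that $\nabla u(p_0)=-\alpha e_0$ with $\alpha>0$. Then
\[
u(p_0\,\delta_rp)-u(p_0)=-\alpha rx+o(r),
\]
uniformly for $p$ in bounded sets. Time is rescaled by $r^2$, so $E_{P_0,r}$ is $\bar\eps$-flat for small $r$. It is a solution of multiplicity one by Lemmas \ref{exist} and \ref{one}. By Theorem \ref{flat}, $\Gamma$ is a smooth hypersurface near $P_0$.

Since $\Gamma$ is also the graph of the Lipschitz function $u$, the vector $\p_t$ is not tangent to it. Therefore $u$ is smooth near $p_0$, and $\nabla u\neq0$ in a smaller neighborhood. Let $\Omega'$ be the union of these neighborhoods. Then $\Omega\setminus\Omega'$ is a null set, and the Euclidean coarea formula gives $\mathcal H^{2n}(\{u=t\}\setminus\Omega')=0$ for almost every $t>0$.
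\end{proof}

\end{document}
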